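\documentclass[12pt,notitlepage]{revtex4-1}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prp}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\HH{\mathcal H}\def\DD{\mathcal D}\def\CC{\mathbb C}\def\RR{\mathbb R}
\def\Tr{\mathrm{Tr}\,}\def\Re{\mathrm{Re}\,}\def\dG{d\Gamma}
\def\la{\langle}\def\ra{\rangle}\def\qed{\hfill$\square$}

\begin{document}

\title{Universality of the Hall conductivity\\ up to interactions of the order of the gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Hall conductivity of gapped lattice fermions is unchanged by any charge-conserving interaction whose strength per site is below a universal constant times the one-particle gap. The linear dependence on the gap is optimal. Translation invariance is not needed, and density-density interactions need only be summable. The proof rests on a maximum principle for overlaps with fermionic Gaussian states, which also gives a many-body gap in the same range of couplings for arbitrary, even non-local, hopping.
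\end{abstract}
\maketitle

\section{Introduction}

The Hall conductivity of a two-dimensional insulator is an integer multiple of $e^2/h$. For independent electrons this integer is a Chern number \cite{TKNN}, and it survives every one-body perturbation smaller than the gap $\delta$ at the Fermi level. It is natural to expect the same of a many-body interaction whose strength $U$ per site is small compared with $\delta$. The norm of such a perturbation grows with the volume, however, so ordinary perturbation theory does not apply.

For interacting electrons, quantization was first derived after averaging over the fluxes through a torus \cite{NTW,AS}. The average was later removed \cite{HM,BBDF}. All these works assume a many-body gap.

Giuliani, Mastropietro and Porta \cite{GMP} dispensed with this assumption. For periodic systems with rapidly decaying hopping and density-density interaction, they proved that the Kubo conductivity is independent of $U$ for $|U|<U_0$. Their expansion gives $U_0=({\rm const.})\,\delta^3$. Stability of the many-body gap was then established in \cite{Ha,DS,Ko}, and has recently been applied to Hofstadter models at arbitrary flux \cite{MMMTW}. In these results the admissible coupling depends on the locality of the free system as well as on its gap. For instance, \cite{DS} requires $U$ to be small compared with the inverse of the space-time $L^1$ norm of the free propagator; for general exponentially decaying hopping in two dimensions, the resulting bound on the gap is $\delta-O(|U|^{1/3})$. Couplings comparable to $\delta$, or larger, have been reached for the Haldane model \cite{GMP2,FGR}, by a renormalization group analysis of its Dirac points.

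In this work we obtain $U_0=c\,\delta$ for general models, with a universal constant $c$. We use no expansion. We describe a state by its overlaps with fermionic Gaussian states, which form a holomorphic function on the unit ball of antisymmetric matrices. At a point where the ratio of two such functions is extremal, the boundary Schwarz lemma shows that a local interaction is dominated by the number of quasi-particles, and hence by the free Hamiltonian. The free Hamiltonian enters only through the fact that it generates contractions. This is why its range plays no role.

The idea of deducing a spectral gap from the contraction of a complex cone is due to Rugh \cite{Ru}; see also \cite{Du}. Gaps of quantum spin systems have recently been derived from Lee--Yang theorems \cite{RT,BGLW,Ho}; in particular, \cite{BGLW} applies the Schwarz lemma to a ratio of generating polynomials. A Lee--Yang theorem for certain interacting fermions is proved in \cite{RMZT}. Those results concern operators with a special structure. The new ingredient here is a cone that is preserved under arbitrary small local interactions. Informally, the outcome is as follows.

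\medskip
{\it Let a free Fermi system on a two-dimensional lattice, periodic or not, have a gap $\delta$ at the Fermi level. Add a charge-conserving interaction of strength at most $c\,\delta$ per site. Then the ground state is unique and gapped, the longitudinal conductivity vanishes, and the Hall conductivity keeps its non-interacting value. For interactions of strength $C\delta$ the last statement can fail.}
\medskip

Section \ref{s2} contains the definitions and the precise statements. In section \ref{s3} we state a bound on imaginary-time correlations and relate these correlations to the Kubo formula. Section \ref{s4} deduces universality from this bound and from the gap. Both are proved in section \ref{s5}, which is the core of the paper. Section \ref{s6} treats the infinite volume limit, and the appendix shows that the threshold is of optimal order.

\section{The model and the main result}\label{s2}

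\subsection{Lattice fermionic operators}

Let $\Lambda\subset\RR^2$ be a Bravais lattice with cell area $\mathcal A$ and reciprocal lattice $\Lambda^*$. The set of modes is $X=(\Lambda/L\Lambda)\times\mathcal I$, where $\mathcal I$ is a finite set of orbitals. The mode $x=(\vec x,\sigma)$ has position $q_x=\vec x+\vec r_\sigma\in\RR^2/L\Lambda$ and canonical fermionic operators $\psi^\pm_x$. We put $n_x=\psi_x^+\psi_x^-$.

A {\it monomial} $O_\alpha$ is a product of an even number $\ell_\alpha\ge2$ of operators $\psi^\pm_x$. The modes that occur in it form the set $X_\alpha$. An {\it interaction} is a finite sum $V=\sum_\alpha v_\alpha O_\alpha$, with $v_\alpha\in\CC$ and with repetitions allowed. Its strength per site is
\begin{equation}
\|V\|_\kappa=\max_{x\in X}\sum_{\alpha:\,x\in X_\alpha}\kappa^{\ell_\alpha}|v_\alpha|,\qquad \kappa:=1440 .
\end{equation}
This norm does not involve distances.

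\subsection{The Hamiltonian and the Gibbs state}

The Hamiltonian is
\begin{equation}\label{H}
\HH=\HH^{(0)}+V,\qquad \HH^{(0)}=\sum_{x,y\in X}h_{xy}\psi^+_x\psi^-_y ,
\end{equation}
where $h$ is a self-adjoint matrix that includes the chemical potential. We assume the {\it gap condition}
\begin{equation}\label{gap}
{\rm spec}(h)\cap(-\delta,\delta)=\emptyset,\qquad\delta>0 .
\end{equation}
The Gibbs state is $\la O\ra_\beta=\Tr (e^{-\beta\HH}O)/\Tr e^{-\beta\HH}$.

\subsection{The current and the conductivity}\label{s2c}

Write $\HH=\sum_\alpha v_\alpha O_\alpha$, now including the hopping terms, and assume that every $O_\alpha$ conserves the charge. Each term carries a vector $d_\alpha\in\RR^2$. Modulo $L\Lambda$, it equals the sum of the positions of the particles created by $O_\alpha$ minus the sum of the positions of those annihilated. For a hopping term $d_\alpha$ is the displacement, and for a product of densities $d_\alpha=0$. A constant vector potential $A\in\RR^2$ is introduced by
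\begin{equation}
\HH(A)=\HH^{(0)}(A)+V(A)=\sum_\alpha v_\alpha e^{-iA\cdot d_\alpha}O_\alpha .
\end{equation}
We require $\HH^{(0)}(A)$ and $V(A)$ to be self-adjoint. We also require that, for some real $p>2$,
\begin{equation}\label{mom}
\max_{x\in X}\sum_{\alpha:\,x\in X_\alpha}\kappa^{\ell_\alpha}(1+|d_\alpha|)^p|v_\alpha|\le M .
\end{equation}
The current and the Schwinger term are $J_i(A)=\partial_i\HH(A)$ and $\mathcal S_{ij}(A)=\partial_i\partial_j\HH(A)$. We omit the argument when $A=0$. In units $e=\hbar=1$, the Kubo conductivity at switching rate $\omega>0$ is
\begin{equation}\label{kubo}
\sigma^{\beta,L}_{ij}(\omega)=\frac1{\mathcal AL^2\omega}\Big(i\int_{-\infty}^0dt\,e^{\omega t}\big\la[e^{i\HH t}J_ie^{-i\HH t},J_j]\big\ra_\beta+\la\mathcal S_{ij}\ra_\beta\Big).
\end{equation}

Let $\mathbb T_L=\RR^2/L^{-1}\Lambda^*$ be the torus of fluxes. For large $L$ the ground state of $\HH^{(0)}(A)$ is simple for every $A$; see section \ref{s4}. With $\mathcal P(A)$ the projection onto it, the non-interacting Chern number is
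\begin{equation}\label{chern}
\nu_L=\frac i{2\pi}\int_{\mathbb T_L}d^2A\ \Tr\mathcal P[\partial_1\mathcal P,\partial_2\mathcal P]\in\mathbb Z .
\end{equation}

\subsection{The main result}

Below, $\epsilon_{12}=-\epsilon_{21}=1$ and $\epsilon_{11}=\epsilon_{22}=0$.

\begin{theorem}{\bf[Universality of the conductivity]}\label{main}
Assume \eqref{gap} and the hypotheses of section \ref{s2c}, and let
$$\|V\|_\kappa\le\delta/50 .$$
There are $C$ and $L_0$, depending only on $\delta,p,M,\Lambda,|\mathcal I|$, such that for $L\ge L_0$, $\beta\ge6/\delta$ and $0<\omega\le1$,
\begin{equation}\label{mainbound}
\Big|\sigma^{\beta,L}_{ij}(\omega)-\epsilon_{ij}\frac{\nu_L}{2\pi}\Big|\le C\Big(\omega+\frac{L^{2-p}}\omega+\frac1{\beta\omega^2}\Big).
\end{equation}
\end{theorem}

In the setting of \cite{GMP}, $h$ is translation invariant, and the Bloch bands are at distance $\delta_\mu>0$ from the chemical potential. The interaction is $V=U\sum v_{\sigma\sigma'}(\vec x-\vec y)n_{(\vec x,\sigma)}n_{(\vec y,\sigma')}$. Both the hopping and $v$ are periodizations of kernels on $\Lambda$ that decay faster than any power. The conductivity $\sigma_{ij}(U)$ is defined by replacing $L^{-2}\la\cdot\ra_\beta$ in \eqref{kubo} by $\lim_{\beta\to\infty}\lim_{L\to\infty}L^{-2}\la\cdot\ra_\beta$, and then letting $\omega\to0^+$.

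\begin{cor}\label{cor}
In the setting of \cite{GMP}, let $\|v\|_1=\max_\sigma\sum_{\sigma'}\sum_{\vec x\in\Lambda}|v_{\sigma\sigma'}(\vec x)|$. Then the limits defining $\sigma_{ij}(U)$ exist, and
$$\sigma_{ij}(U)=\sigma_{ij}(0)\qquad\text{for all real $U$ with}\quad |U|\le\frac{\delta_\mu}{100\,\kappa^4\|v\|_1}.$$
\end{cor}

The next theorem involves neither a lattice nor charge conservation.

\begin{theorem}{\bf[Stability of the gap]}\label{thgap}
Let $X$ be any finite set, let $h$ be any self-adjoint matrix satisfying \eqref{gap}, and let $V$ be a self-adjoint interaction with $\|V\|_\kappa<\delta/12$. Then the lowest eigenvalue of $\HH$ on Fock space is simple, and the gap above it is at least $\delta-12\|V\|_\kappa$.
\end{theorem}

{\bf Remarks.}
\begin{itemize}
\item The threshold is optimal up to its numerical constant, which we have not tried to improve. The appendix gives models with bounded finite-range hopping, $\|v\|_1=1$ and $\delta_\mu\to0$, for which $\sigma_{12}(U)\ne\sigma_{12}(0)$ at some $|U|\le C\delta_\mu$.
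\item The threshold does not depend on $p$ or $M$. For density-density interactions, \eqref{mom} only asks for summability, so a decay like $|\vec x|^{-2-\varepsilon}$ is allowed.
\item In \eqref{mainbound} the limits $L\to\infty$ and $\beta\to\infty$ may be taken in any order.
\item Theorem \ref{main} covers every realization of disorder that leaves the spectral gap open. It does not cover a mobility gap, nor the unscreened Coulomb interaction.
\end{itemize}

\section{Imaginary times and Matsubara frequencies}\label{s3}

Given interactions $O,O'$, let $O'_t=e^{t\HH}O'e^{-t\HH}$. For $|t|\le\beta/2$ define
$$K_\beta(t)=\mathbf 1(t>0)\la O'_tO\ra_\beta+\mathbf 1(t\le0)\la OO'_t\ra_\beta-\la O'\ra_\beta\la O\ra_\beta,$$
and for real $\omega$ put $\widehat K_\beta(\omega)=\int_{-\beta/2}^{\beta/2}dt\,e^{-i\omega t}K_\beta(t)$. The following bounds are proved in section \ref{s5}.

\begin{prp}{\bf[Analyticity and decay]}\label{an}
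Assume \eqref{gap}. Let $V$ be an interaction, not necessarily self-adjoint, with $\|V\|_\kappa<\delta/40$, and let $\beta'\ge\beta\ge6/\delta$. Then $\Tr e^{-\beta\HH}\ne0$. With $C_O=|X|\,\|O\|_\kappa$ and $C_{O,O'}=120\,C_O\|O'\|_\kappa/\delta$, and for all $\tau\ge0$,
\begin{align}
|\la O\ra_\beta|&\le C_O, &\int_{\tau\le|t|\le\beta/2}|K_\beta(t)|\,dt&\le C_{O,O'}e^{-\delta\tau},\label{an1}\\
|\la O\ra_\beta-\la O\ra_{\beta'}|&\le2C_Oe^{-\delta\beta/2}, &\int_{|t|\le\beta/2}|K_\beta(t)-K_{\beta'}(t)|\,dt&\le C_{O,O'}e^{-\delta\beta/2}.\label{an2}
\end{align}
\end{prp}

In particular $\la O\ra_\beta$ and $\widehat K_\beta(\omega)$ are holomorphic in the coefficients of $V$. Moreover, every $\omega$-derivative of $\widehat K_\beta$ is bounded by a constant times $C_{O,O'}$, uniformly in $\beta$.

In the rest of this section and in sections \ref{s4} and \ref{s6}, $C$ and $O(\cdot)$ refer to constants with the dependence allowed in theorem \ref{main}. We write $\widehat K_{ij}$ for $\widehat K_\beta$ with $O'=J_i$ and $O=J_j$. Its real-time counterpart is
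$$\mathcal R_{ij}(\omega)=-i\int_{-\infty}^0dt\,e^{\omega t}\big\la[e^{i\HH t}J_ie^{-i\HH t},J_j]\big\ra_\beta .$$

\begin{lemma}{\bf[Reconstruction]}\label{rec}
Under the hypotheses of theorem \ref{main}, $\mathcal R_{ij}(\omega)=\widehat K_{ij}(\omega)$ if $\omega$ is a positive multiple of $2\pi/\beta$. For every $\omega>0$,
$$|\mathcal R_{ij}(\omega)-\widehat K_{ij}(\omega)|\le CL^2\beta^{-1}(1+\omega^{-1}).$$
\end{lemma}

{\bf Proof.} Let $E_a$ be the eigenvalues of $\HH$, let $\rho_a$ be their Gibbs weights, and put $E_{ba}=E_b-E_a$. Then
\begin{equation}\label{R}
\mathcal R_{ij}(\omega)=\sum_{a,b}\frac{(\rho_a-\rho_b)(J_i)_{ab}(J_j)_{ba}}{E_{ba}+i\omega}.
\end{equation}
At a Matsubara frequency, cyclicity of the trace lets us compute $\widehat K_{ij}$ by integrating over $[0,\beta]$. For $\omega>0$ this gives \eqref{R}. For $\omega=0$ and $i=j$ it gives
\begin{equation}\label{chi}
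\chi_i:=\sum_{E_a\ne E_b}\frac{\rho_a-\rho_b}{E_{ba}}|(J_i)_{ab}|^2\le\widehat K_{ii}(0)\le CL^2,
\end{equation}
because the remaining part $\beta(\sum_{E_a=E_b}\rho_a|(J_i)_{ab}|^2-\la J_i\ra_\beta^2)$ is non-negative.

Since $E_{ba}^2+\omega^2\ge2\omega|E_{ba}|$, the Cauchy--Schwarz inequality gives $|\mathcal R'_{ij}(\omega)|\le\sqrt{\chi_i\chi_j}/(2\omega)$. By \eqref{an1}, $|\widehat K_{ij}'|\le CL^2$. The claim follows by comparing $\omega$ with the Matsubara frequency in $[\omega,\omega+2\pi/\beta)$. \qed

\section{Universality and flux insertion}\label{s4}

In this section we prove theorem \ref{main}, assuming theorem \ref{thgap} and proposition \ref{an}. As in \cite{NTW,AS}, the average of the conductivity over $\mathbb T_L$ is a Chern number. Insensitivity to the fluxes is familiar in gapped systems \cite{HM,BBDF,Wa}; here it follows from periodicity and analyticity.

Fix $i,j$. Using $\HH(A)$ and its derivatives in place of $\HH$, $J_i$, $J_j$ and $\mathcal S_{ij}$, define
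$$G_\beta(\omega,A)=\frac1{\mathcal AL^2}\big(\la\mathcal S_{ij}(A)\ra_\beta-\widehat K_{ij}(\omega)\big).$$
By lemma \ref{rec}, for $0<\omega\le1$,
\begin{equation}\label{sG}
\omega\,\sigma_{ij}^{\beta,L}(\omega)=G_\beta(\omega,0)+O\big(1/(\beta\omega)\big).
\end{equation}

{\it Periodicity.} For $g\in L^{-1}\Lambda^*$, the unitary $u_g=\exp(-i\sum_xg\cdot q_x\,n_x)$ is well defined, and $\HH(A+g)=u_g\HH(A)u_g^*$. Hence $G_\beta(\omega,\cdot)$ and the spectrum of $\HH(A)$ are functions on $\mathbb T_L$.

It therefore suffices to consider a ball $|A|\le C/L$ that contains a fundamental cell in its interior. On this ball write $\HH(A)=\HH^{(0)}+V_A$. For $L\ge L_0$,
$$\|V_A\|_\kappa\le\|V\|_\kappa+M|A|\le\delta/45 .$$
So theorem \ref{thgap} and proposition \ref{an} apply. They still apply when $V$ is replaced by $\lambda V$ with $0\le\lambda\le1$.

\medskip
{\it Independence of the fluxes.} Write $p-2=n+\theta$, with $n\ge0$ an integer and $0<\theta\le1$. By \eqref{mom}, the map $A\mapsto(V_A,J_i(A),J_j(A),\mathcal S_{ij}(A))$ has bounded derivatives up to order $n$ in the norm $\|\cdot\|_\kappa$. Those of order $n$ are $\theta$-H\"older, with constants independent of $L$.

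By proposition \ref{an}, $G_\beta$ is a holomorphic function of these four interactions. It is bounded uniformly in $\beta,L,\omega$ when the first has norm below $\delta/40$ and the others have norm below $2M$. Cauchy's estimates bound its derivatives of each order. Consequently the $n$-th derivatives of $G_\beta(\omega,\cdot)$ are uniformly $\theta$-H\"older, and oscillate by $O(L^{-\theta})$ over a cell.

A derivative of a periodic function has mean zero, so it is bounded by its oscillation. Integrating $n$ times, each time over a distance $O(1/L)$, we obtain
\begin{equation}\label{avg}
G_\beta(\omega,0)=\overline{G_\beta(\omega,\cdot)}+O(L^{2-p}),
\end{equation}
where the bar denotes the average over $\mathbb T_L$.

\medskip
{\it The average.} By \eqref{an1} and \eqref{an2}, $G_\beta$ converges as $\beta\to\infty$ to a limit $G_\infty$, with error $O(e^{-\delta\beta/2})$, and $|\partial_\omega^2G_\infty|\le C$. By theorem \ref{thgap}, $\HH(A)$ has a simple lowest eigenvalue $E_0(A)$; let $\mathcal P_V(A)$ be its eigenprojection. In an eigenbasis of $\HH(A)$,
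$$\mathcal AL^2G_\infty(\omega,A)=(\mathcal S_{ij})_{00}-\sum_{a\ne0}\Big[\frac{(J_i)_{0a}(J_j)_{a0}}{E_{a0}+i\omega}+\frac{(J_j)_{0a}(J_i)_{a0}}{E_{a0}-i\omega}\Big].$$
Perturbation theory for a simple eigenvalue identifies the first two Taylor coefficients in $\omega$:
$$\mathcal AL^2G_\infty(0,A)=\partial_i\partial_jE_0(A),\qquad\mathcal AL^2\partial_\omega G_\infty(0,A)=i\,\Tr\mathcal P_V[\partial_i\mathcal P_V,\partial_j\mathcal P_V].$$
The first has average zero, because $E_0$ is periodic.

The second is the curvature of the line bundle ${\rm Ran}\,\mathcal P_V(A)$ over $\mathbb T_L$, glued by the commuting unitaries $u_g$. Its integral is $2\pi\epsilon_{ij}$ times an integer. The ground state stays simple along the path $\lambda V$, so this integer is continuous in $\lambda$ and equals $\nu_L$. Since $\mathbb T_L$ has area $(2\pi)^2/(\mathcal AL^2)$,
$$\overline{G_\beta(\omega,\cdot)}=\omega\,\epsilon_{ij}\frac{\nu_L}{2\pi}+O(\omega^2+e^{-\delta\beta/2}).$$
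Together with \eqref{sG} and \eqref{avg}, this proves \eqref{mainbound}. \qed

\section{Analyticity and the spectral gap}\label{s5}

We now prove theorem \ref{thgap} and proposition \ref{an}. We first study Hamiltonians whose free part is positive, so that the free ground state is the vacuum. In section \ref{s5d} we reduce \eqref{H} to this case.

\subsection{Gaussian states}

Let $Y$ be a finite ordered set of modes, with operators $a_j,a_j^*$ and vacuum $|0\ra$. We use the following notation.
\begin{itemize}
\item For $u,v\in\CC^Y$, $a(u)=\sum_ju_ja_j$ and $u\wedge v=uv^T-vu^T$.
\item For $Z\subset Y$, $a_Z$ and $a^*_Z$ are ordered products, and $N_Z=\sum_{j\in Z}a^*_ja_j$.
\item $\Gamma$ and $\dG$ are the multiplicative and the additive second quantization.
\item For matrices, $\|\cdot\|$ is the operator norm and $\|\cdot\|_1$ is the trace norm.
\end{itemize}
For a complex antisymmetric matrix $B$ and an even vector $\Psi$, let
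$$\la B|=\la0|\exp\Big(\frac12\sum_{j,l}B_{jl}a_ja_l\Big),\qquad f_\Psi(B)=\la B|\Psi\ra,\qquad g_\Psi(B)_{jl}=\la B|a_ja_l|\Psi\ra .$$
The polynomial $f_\Psi$ determines $\Psi$. For any matrix $S$,
\begin{equation}\label{cov}
a(u)\Gamma(S)=\Gamma(S)a(S^Tu),\qquad\la B|\Gamma(S)=\la S^TBS| .
\end{equation}
Let $\DD$ be the set of antisymmetric matrices with $\|B\|\le1$. Our cone is
$$\mathcal C=\big\{\Psi\text{ even}:\ \|g_\Psi(B)\|<|f_\Psi(B)|\text{ for all }B\in\DD\big\}.$$
It contains the vacuum.

Suppose that $\Psi\ne0$ and that $\|g_\Psi\|\le|f_\Psi|$ on $\DD$. The derivative of $f_\Psi$ in a direction $\Delta$ is $\frac12\sum\Delta_{jl}(g_\Psi)_{jl}$, whose modulus is at most $\frac12\|\Delta\|_1|f_\Psi|$. Since $\DD$ is convex, Gronwall's inequality gives
\begin{equation}\label{lip}
|f_\Psi(B')|\le e^{\|B-B'\|_1/2}|f_\Psi(B)|\qquad(B,B'\in\DD).
\end{equation}
In particular $f_\Psi$ has no zeros in $\DD$.

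We next define local deformations of $B$. Fix $Z\subset Y$ and put $n=|Z|$. Let $P$ be the projection onto $\CC^Z$, and $Q=1-P$. Define $\Theta:\CC^Z\oplus\CC^Z\to\CC^Y$ by $\Theta(y,y')=y+QBy'$. For an antisymmetric $2n\times2n$ matrix $T$, set
$$B[T]=QBQ+\Theta T\Theta^T .$$
Then $B=B[T_B]$, where $T_B=\left(\begin{smallmatrix}PBP&-1\\1&0\end{smallmatrix}\right)$.

\begin{lemma}\label{loc}
(i) If $B\in\DD$ and $\|T\|\le1/2$, then $\|\Theta\|\le1$, $B[T]\in\DD$ and $\|B[T]-B\|_1\le4n$.

(ii) Let $B$ be antisymmetric with $\|PBP\|\le1$. Let $Z_+\cup Z_-=Z$, with $|Z_+|+|Z_-|$ even. Then for every even vector $\Phi$,
$$|\la B|a^*_{Z_+}a_{Z_-}|\Phi\ra|\le32^n\max_{\|T\|\le1/4}|f_\Phi(B[T])| .$$
\end{lemma}

{\bf Proof.} (i) Put $B_0=QBQ$. From $QBB^*Q\le Q$ we get
$$\Theta\Theta^*=P+QBPB^*Q\le1-B_0B_0^* .$$
Since $B_0^T=-B_0$, this says that $\|\Theta^Tu\|^2\le\|u\|^2-\|B_0u\|^2$ for all $u$. Let $u,v$ be unit vectors, and let $r=\min(\|B_0u\|,\|B_0v\|)$. Then
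$$|u^TB[T]v|\le r+\tfrac12(1-r^2)\le1 .$$
Finally, $B[T]-B=\Theta(T-T_B)\Theta^T$ has rank at most $2n$ and norm at most $2$.

(ii) Let $\theta_\mu=a(\Theta e_\mu)$ for $1\le\mu\le2n$. The first $n$ of these operators are the $a_j$ with $j\in Z$. The others involve only modes outside $Z$. We have
\begin{equation}\label{BT}
\la B[T]|=\la B_0|\exp\Big(\frac12\sum_{\mu,\nu}T_{\mu\nu}\theta_\mu\theta_\nu\Big).
\end{equation}
For $T=T_B$, expand the exponential in ordered monomials in the $\theta_\mu$. There are at most $4^n$ of them. Their coefficients are Pfaffians of principal submatrices of $T_B$, and are at most $2^n$ in modulus because $\|T_B\|\le2$.

For $j\in Z$ we have $\la B_0|a_j^*=0$. Hence multiplication on the right by $a_j^*$ acts on these monomials as a formal derivative, and multiplication by $a_j$ appends a factor. So $\la B|a^*_{Z_+}a_{Z_-}$ is a combination of covectors $\la B_0|\theta_{\mu_1}\cdots\theta_{\mu_{2m}}$ with distinct indices, and the moduli of the coefficients add up to at most $8^n$.

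To bound one such term, take $T=\sum_{l=1}^mz_l\,e_{\mu_{2l-1}}\wedge e_{\mu_{2l}}$, so that $\|T\|=\max_l|z_l|$. By \eqref{BT}, $\la B_0|\theta_{\mu_1}\cdots\theta_{\mu_{2m}}|\Phi\ra$ is the coefficient of $z_1\cdots z_m$ in $f_\Phi(B[T])$. Cauchy's estimate on $|z_l|=1/4$ contributes the remaining factor $4^m\le4^n$. \qed

\subsection{The boundary estimate}

For an even operator $W=\sum w_{Z_+Z_-}a^*_{Z_+}a_{Z_-}$, define
$$\|W\|_*=\max_{j\in Y}\sum_{Z_+\cup Z_-\ni j}240^{|Z_+\cup Z_-|}|w_{Z_+Z_-}| .$$
The number $240$ is chosen because $32e^2<240$. A constant term in $W$ does not contribute to this norm.

The next lemma shows that, at an extremal point, $W$ is dominated by the number operator. We allow a larger set of modes $\widehat Y\supset Y$. The operators $W$ and $\dG(k)$ do not act on the extra modes, and contractions of $\CC^Y$ are extended to them by the identity.

\begin{lemma}{\bf[Boundary estimate]}\label{bd}
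Let $k\ge\delta'$ be a self-adjoint matrix on $\CC^Y$, and let $\|W\|_*\le w$. Let $B$ be an antisymmetric matrix on $\CC^{\widehat Y}$ whose $Y\times Y$ block is in $\DD$. Let $\Psi,\Xi$ be even vectors, and put $\varphi=f_\Xi/f_\Psi$. Suppose that, for some numbers $\eta_j\ge0$:
\begin{enumerate}
\item[(a)] $f_\Psi(S^TBS)\ne0$ and $\Re\varphi(S^TBS)\ge0$ for every contraction $S$ of $\CC^Y$, and $\varphi(B)=0$;
\item[(b)] for every $Z\subset Y$ and $\|T\|\le1/2$, we have $0<|f_\Psi(B[T])|\le e^{2|Z|}|f_\Psi(B)|$ and $\Re\varphi(B[T])\ge-\sum_{j\in Z}\eta_j$.
\end{enumerate}
Then $D:=-\la B|N_Y|\Xi\ra/f_\Psi(B)$ is real and non-negative, and
\begin{equation}\label{key}
\Re\frac{\la B|\dG(k)+W|\Xi\ra}{f_\Psi(B)}\le-(\delta'-6w)D+2w\sum_{j\in Y}\eta_j .
\end{equation}
\end{lemma}

{\bf Proof.} Fix a non-empty $Z\subset Y$. Let $S_r=Q+rP$ and $\phi(r)=\varphi(S_rBS_r)$. By (a), $\phi$ is holomorphic near the closed unit disc, $\Re\phi\ge0$ on this disc, and $\phi(1)=0$. Thus $r=1$ minimizes $\Re\phi$, and $\phi'(1)$ is real and non-positive.

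Since $\Gamma(S_r)=r^{N_Z}$ and $f_\Xi(B)=0$, \eqref{cov} gives
$$D_Z:=-\phi'(1)=-\la B|N_Z|\Xi\ra/f_\Psi(B).$$
Hence $D_Z=\sum_{j\in Z}D_{\{j\}}$, all the terms are non-negative, and $D=D_Y$.

We claim that
\begin{equation}\label{julia}
|\phi(0)|\le2D_Z ,
\end{equation}
which is a form of Julia's lemma. If $\Re\phi(0)=0$, then $\phi$ is constant and there is nothing to prove. Otherwise $\zeta=(\phi-\phi(0))/(\phi+\overline{\phi(0)})$ maps the closed disc into itself, with $\zeta(0)=0$ and $|\zeta(1)|=1$. The Schwarz lemma gives
$$1\le|\zeta'(1)|=2D_Z\,\Re\phi(0)/|\phi(0)|^2,$$
and \eqref{julia} follows.

Let $\eta_Z=\sum_{j\in Z}\eta_j$ and $\|T\|\le1/4$. By (b), the function $z\mapsto\varphi(B[2zT])+\eta_Z$ has non-negative real part on the unit disc. Its value at $z=0$ is $\phi(0)+\eta_Z$. By Carath\'eodory's inequality, its other Taylor coefficients are at most $2(\Re\phi(0)+\eta_Z)$ in modulus. Evaluating at $z=1/2$, we find
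$$|\varphi(B[T])|\le3|\phi(0)|+2\eta_Z\le6D_Z+2\eta_Z .$$
Combining this with (b) and lemma \ref{loc}(ii), we get, for $Z_+\cup Z_-=Z$,
$$|\la B|a^*_{Z_+}a_{Z_-}|\Xi\ra|\le240^{|Z|}\,|f_\Psi(B)|\sum_{j\in Z}(6D_{\{j\}}+2\eta_j).$$
The constant term of $W$ contributes nothing, since $f_\Xi(B)=0$. Summing over the other terms gives
$$|\la B|W|\Xi\ra/f_\Psi(B)|\le w\Big(6D+2\sum_j\eta_j\Big).$$

For the free part, apply (a) to the contractions $S=e^{-s(k-\delta')}$ with $s\ge0$, and differentiate at $s=0$. This gives $\Re\big(\la B|\dG(k)-\delta'N_Y|\Xi\ra/f_\Psi(B)\big)\le0$, and \eqref{key} follows. \qed

\subsection{Invariance and contraction of the cone}

Let $\Pi$ be an orthogonal projection on $\CC^Y$. On the even vectors in ${\rm Ran}\,\Gamma(\Pi)$, consider the equation
\begin{equation}\label{flow}
\partial_t\Psi_t=-\Gamma(\Pi)\big(\dG(k(t))+W(t)\big)\Psi_t ,
\end{equation}
where $k(t)=k(t)^*$ and $W(t)$ are piecewise continuous. The operator $W(t)$ need not be self-adjoint.

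\begin{prp}\label{cone}
Assume that $k(t)\ge\delta'$ and $\|W(t)\|_*\le w<\delta'/10$. Let $\Psi_t$ solve \eqref{flow}, with $\Psi_0\in\mathcal C$.

(i) $\Psi_t\in\mathcal C$ for all $t\ge0$.

(ii) Let $\Phi_t$ be another solution, let $m_t=f_{\Phi_t}/f_{\Psi_t}$, and let $\Sigma_t\subset\CC$ be the convex hull of $m_t(\DD)$. Then the sets $\Sigma_t$ decrease with $t$, and
$${\rm diam}\,\Sigma_t\le e^{-2(\delta'-6w)t}\,{\rm diam}\,\Sigma_0 .$$
\end{prp}

{\bf Proof.} Let $m_t$ be the ratio associated with two solutions. By \eqref{cov}, $m_t(B)=m_t(\Pi^TB\Pi)$. So we may always assume that $B=\Pi^TB\Pi$, in which case $\la B|\Gamma(\Pi)=\la B|$. At such a point,
\begin{equation}\label{dm}
\partial_tm_t(B)=\frac{\la B|\dG(k)+W|\Xi\ra}{f_{\Psi_t}(B)},\qquad\Xi=m_t(B)\Psi_t-\Phi_t .
\end{equation}
The corresponding function in lemma \ref{bd} is $\varphi=m_t(B)-m_t$.

(i) Add two modes $o,o'$, and extend $\Pi$ to them by the identity. Then $\Psi_t$ and $\Phi_t:=a_o^*a_{o'}^*\Psi_t$ both solve \eqref{flow}. For $u,v\in\CC^Y$ and $c\in\CC$, denote by $(B,u,v,c)$ the matrix
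$$B+u\wedge e_o+v\wedge e_{o'}+c\,e_o\wedge e_{o'} .$$
Its covector is $\la B|(1+a(u)a_o)(1+a(v)a_{o'})(1+c\,a_oa_{o'})$. Hence
$$f_{\Psi_t}(B,u,v,c)=f_{\Psi_t}(B),\qquad m_t(B,u,v,c)=\frac{u^Tg_{\Psi_t}(B)v}{f_{\Psi_t}(B)}-c .$$

Suppose that $\Psi_t$ leaves $\mathcal C$, and consider the first time at which it does. At this time $\Psi_t\ne0$ and $\|g_{\Psi_t}\|\le|f_{\Psi_t}|$ on $\DD$. So \eqref{lip} holds, and
\begin{equation}\label{mb}
|m_t(B',u',v',c')|\le\|u'\|\,\|v'\|+|c'|\qquad(B'\in\DD).
\end{equation}
There are $B\in\DD$ and unit vectors $u,v$ such that $m_t(\widehat B)=1$, where $\widehat B=(B,u,v,0)$. We may replace $\widehat B$ by $(\Pi^TB\Pi,\Pi^Tu,\Pi^Tv,0)$; the vectors remain of unit length by \eqref{mb}. At earlier times $|m_t(\widehat B)|<1$, so the left derivative of $\Re m_t(\widehat B)$ is non-negative. We show that it is negative, by applying lemma \ref{bd} at $\widehat B$ with $\varphi=1-m_t$.

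A contraction $S$ sends $\widehat B$ to $(S^TBS,S^Tu,S^Tv,0)$. So (a) follows from \eqref{mb}.

To check (b), fix $Z\subset Y$, and put $\tilde u=(0,Pu)$ and $\tilde v=(0,Pv)$ in $\CC^Z\oplus\CC^Z$. The map $\Theta$ associated with $\widehat B$ is $\Theta-e_o\tilde u^T-e_{o'}\tilde v^T$, where $\Theta$ is now the map associated with $B$. Therefore
$$\widehat B[T]=(B[T],u',v',c'),\qquad u'=Qu-\Theta T\tilde u,\quad v'=Qv-\Theta T\tilde v,\quad c'=\tilde u^TT\tilde v .$$
The bounds on $f_{\Psi_t}$ in (b) follow from \eqref{lip} and lemma \ref{loc}(i). Next, $\|\Theta^*Qu\|=\|PB^*Qu\|\le\|PB^*u\|+\|Pu\|$. So for $\|T\|\le1/2$,
$$\|u'\|^2\le1-\|Pu\|^2+\big(\|PB^*u\|+\|Pu\|\big)\|Pu\|+\tfrac14\|Pu\|^2\le1+\tfrac12\|PB^*u\|^2+\tfrac34\|Pu\|^2 .$$
The same holds for $v'$, and $|c'|\le\frac14(\|Pu\|^2+\|Pv\|^2)$. By \eqref{mb}, $|m_t(\widehat B[T])|\le1+\sum_{j\in Z}\eta_j$, where
$$\eta_j=|u_j|^2+|v_j|^2+|(B^*u)_j|^2+|(B^*v)_j|^2,\qquad\sum_{j\in Y}\eta_j\le4 .$$
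This proves (b).

The number $D$ is the derivative at $r=1$ of $r\mapsto m_t(r^2B,ru,rv,0)$. This function is bounded by $1$ on the unit disc, vanishes to second order at $0$, and equals $1$ at $r=1$. The Schwarz lemma gives $D\ge2$. By \eqref{dm} and \eqref{key},
$$\Re\partial_tm_t(\widehat B)\le-2(\delta'-6w)+8w<0,$$
which is a contradiction.

(ii) Let $|\zeta|=1$, and let $B$ maximize $\Re\zeta m_t$ on $\DD$. By (i), \eqref{lip} and lemma \ref{loc}(i), lemma \ref{bd} applies to $\varphi=\zeta(m_t(B)-m_t)$, with $\widehat Y=Y$ and $\eta_j=0$. Hence
\begin{equation}\label{maxp}
\Re\zeta\,\partial_tm_t(B)\le-2(\delta'-6w)\,\frac d{ds}\zeta m_t(sB)\Big|_{s=1}\le0 .
\end{equation}
A maximum of uniformly Lipschitz functions of $t$ is Lipschitz. For almost every $t$, its derivative equals that of any function attaining the maximum. So $\max_\DD\Re\zeta m_t$ is non-increasing for each $\zeta$, which means that $\Sigma_t$ decreases.

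Now choose $\zeta,B_1,B_2$ with $\zeta(m_t(B_1)-m_t(B_2))={\rm diam}\,\Sigma_t$. Then $B_1$ maximizes $\Re\zeta m_t$, and $B_2$ maximizes $-\Re\zeta m_t$. The function $s\mapsto\zeta(m_t(sB_1)-m_t(sB_2))$ vanishes at $0$, and its modulus on the unit disc is at most ${\rm diam}\,\Sigma_t$. By the Schwarz lemma, its derivative at $s=1$ is at least ${\rm diam}\,\Sigma_t$. Adding the inequalities \eqref{maxp} for $(\zeta,B_1)$ and $(-\zeta,B_2)$, we obtain
$$\frac d{dt}{\rm diam}\,\Sigma_t\le-2(\delta'-6w)\,{\rm diam}\,\Sigma_t$$
for almost every $t$. \qed

\subsection{Quasi-particles and proof of theorem \ref{thgap}}\label{s5d}

Let $(\xi_l)$ be an orthonormal eigenbasis of $h$, with eigenvalues $\varepsilon_l$. Let $c_l$ be the operator $\sum_x\overline{\xi_l(x)}\psi_x^-$ if $\varepsilon_l>0$, and its adjoint if $\varepsilon_l<0$. Up to a constant, $\HH^{(0)}=\sum_l|\varepsilon_l|c_l^*c_l$. We regard the physical Hilbert space as the Fock space of the $c_l$, and measure parity accordingly.

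Put $Y=X\times\{+,-\}$, and define a matrix $R$ by
$$R_{(x,+),l}=\xi_l(x)\mathbf 1(\varepsilon_l>0),\qquad R_{(x,-),l}=\overline{\xi_l(x)}\,\mathbf 1(\varepsilon_l<0).$$
Then $R^*R=1$. With $\tilde a_j=\sum_lR_{jl}c_l$, we have
$$\psi_x^-=\tilde a_{(x,+)}+\tilde a_{(x,-)}^*,\qquad a_j\Gamma(R)=\Gamma(R)\tilde a_j .$$
Let $\Pi=RR^*$. The isometry $\Gamma(R)$ identifies the physical space with ${\rm Ran}\,\Gamma(\Pi)$. It turns $\HH^{(0)}$ into $\dG(k)$, where
$$k=R\,{\rm diag}(|\varepsilon_l|)R^*+\delta(1-\Pi)\ge\delta .$$
It turns a normal-ordered monomial $\tilde a^*_{Z_+}\tilde a_{Z_-}$ into $\Gamma(\Pi)a^*_{Z_+}a_{Z_-}\Gamma(\Pi)$.

We normal order a monomial $O_\alpha$ by Wick's theorem. Each of its $\ell_\alpha$ factors is contracted, or kept as an annihilator, or kept as a creator. For a given set of contracted factors, the coefficient is, up to a sign, the vacuum expectation of their product, so its modulus is at most $1$. Thus $O_\alpha$ yields at most $3^{\ell_\alpha}$ terms. Each has degree at most $\ell_\alpha$ and involves only modes in $X_\alpha\times\{+,-\}$.

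In this way an interaction $O$ becomes $\Gamma(\Pi)W_O\Gamma(\Pi)$, with coefficients $w_{Z_+Z_-}$. Since $\kappa=2\cdot3\cdot240$, the numbers $\bar w_{Z_+Z_-}=2^{|Z_+|+|Z_-|}|w_{Z_+Z_-}|$ satisfy
\begin{equation}\label{norms}
\max_j\sum_{Z_+\cup Z_-\ni j}240^{|Z_+\cup Z_-|}\bar w_{Z_+Z_-}\le\|O\|_\kappa,\qquad\sum_{Z_+,Z_-}240^{|Z_+\cup Z_-|}\bar w_{Z_+Z_-}\le C_O .
\end{equation}
The spare powers of $2$ will be used in section \ref{s5e}.

\medskip
{\bf Proof of theorem \ref{thgap}.} Let $\gamma=2\delta-12\|V\|_\kappa$. Let $E_1\le E_2$ be the two lowest eigenvalues of $\HH$ on even vectors, with orthonormal eigenvectors $\Phi_1,\Phi_2$. Apply proposition \ref{cone} to $\Psi_t=e^{-t\HH}|0\ra$, with $\delta'=\delta$ and $w=\|V\|_\kappa$. The ratios $m^{(l)}_t=e^{-tE_l}f_{\Phi_l}/f_{\Psi_t}$ stay bounded on $\DD$, and their oscillations are $O(e^{-\gamma t})$. In this paragraph the constants may depend on the system, but not on $t$.

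By linear independence there are $B,B'\in\DD$ with
$$\Delta:=f_{\Phi_1}(B)f_{\Phi_2}(B')-f_{\Phi_2}(B)f_{\Phi_1}(B')\ne0 .$$
Since $f_{\Psi_t}=O(e^{-tE_1})$,
$$e^{-t(E_1+E_2)}\Delta=f_{\Psi_t}(B)f_{\Psi_t}(B')\big(m^{(1)}_t(B)m^{(2)}_t(B')-m^{(2)}_t(B)m^{(1)}_t(B')\big)=O(e^{-(2E_1+\gamma)t}).$$
Hence $E_2-E_1\ge\gamma$.

Let $E_{\rm odd}$ be the lowest eigenvalue on odd vectors. Add to $X$ one decoupled mode of energy $\delta$. The even spectrum of the enlarged system consists of the original even spectrum and of the original odd spectrum shifted by $\delta$. The bound just proved gives $|E_{\rm odd}+\delta-E_1|\ge\gamma$.

This remains true when $V$ is replaced by $\lambda V$ with $0\le\lambda\le1$. At $\lambda=0$ the quantity $E_{\rm odd}+\delta-E_1$ is positive. By continuity it is positive at $\lambda=1$, so $E_{\rm odd}-E_1\ge\gamma-\delta=\delta-12\|V\|_\kappa$. \qed

\subsection{Positive temperature and proof of proposition \ref{an}}\label{s5e}

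Let $V(t)$, $|t|\le\beta/2$, be a piecewise continuous family of interactions. Let $\mathcal U(t,s)$ solve $\partial_t\mathcal U(t,s)=-(\HH^{(0)}+V(t))\,\mathcal U(t,s)$, with $\mathcal U(s,s)=1$. Define
$$\la O\ra_{\beta,V(\cdot)}=\frac{\Tr\mathcal U(\beta/2,0)\,O\,\mathcal U(0,-\beta/2)}{\Tr\mathcal U(\beta/2,-\beta/2)}.$$

\begin{lemma}\label{th}
If $\beta\ge6/\delta$ and $\|V(t)\|_\kappa\le\delta/24$, then the denominator does not vanish, and $|\la O\ra_{\beta,V(\cdot)}|\le C_O$. Let $\beta'$ and $V'(\cdot)$ satisfy the same conditions, and let $0\le\tau\le\min(\beta,\beta')/2$. If $V'(t)=V(t)$ for $|t|<\tau$, then
$$|\la O\ra_{\beta,V(\cdot)}-\la O\ra_{\beta',V'(\cdot)}|\le2C_Oe^{-\delta\tau}.$$
\end{lemma}

{\bf Proof.} We fold the time circle, so that its two halves act on two copies of the system.

{\it Doubling.} In the representation of section \ref{s5d}, add a second copy $b_j$ of the modes $a_j$. Let $|E\ra=\exp(\sum_ja_j^*b_j^*)|0\ra$. Then $\la E|=\la B_*|$ for a matrix $B_*$ of norm one. For an even operator $F$ in the $a$ modes, $\Tr F=\la E|F|E\ra$.

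We have $a_j|E\ra=b_j^*|E\ra$ and $a_j^*|E\ra=-b_j|E\ra$. It follows that
$$a^*_{Z_+}a_{Z_-}|E\ra=\pm b^*_{Z_-}b_{Z_+}|E\ra,\quad\dG_a(k)|E\ra=\dG_b(k^T)|E\ra,\quad\Gamma_a(\Pi)|E\ra=\Gamma_b(\Pi^T)|E\ra .$$
Even operators in the two copies commute. So multiplying $F$ on the right by one of the operators on the left of these identities amounts to applying the corresponding $b$ operator to $F|E\ra$.

Let $N$ be the total number operator of the two copies, and let $s(t)=\min(1,\frac12e^{\delta t/4})$. Note that $s(\beta/2)=1$. Regarding physical operators as vanishing on the complement of ${\rm Ran}\,\Gamma(\Pi)$, put
$$\Psi_t=s(t)^N\,\mathcal U(t,0)\,\mathcal U(0,-t)|E\ra,\qquad\Phi_t=s(t)^N\,\mathcal U(t,0)\,O\,\mathcal U(0,-t)|E\ra .$$
Up to a common scalar factor, these vectors solve \eqref{flow} on the doubled set of modes. The projection is $\Pi\oplus\Pi^T$, and the one-particle operator is $k\oplus k^T-\dot s/s\ge3\delta/4$. The interaction is the sum of $W_{V(t)}$ and of the $b$ version of $W_{V(-t)}$, conjugated by $s(t)^N$.

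The conjugation multiplies each coefficient by at most $2^{|Z_+|+|Z_-|}$. By \eqref{norms} we may take $\delta'=3\delta/4$ and $w=\delta/24$. Then $w<\delta'/10$ and $2(\delta'-6w)=\delta$.

{\it The initial vectors.} We have $\Psi_0=\exp(\frac14\sum\Pi_{jl}a_j^*b_l^*)|0\ra$. Denoting all the modes of both copies by $a_j$, this reads $\Psi_0=\exp(\frac12\sum\Omega_{jl}a_j^*a_l^*)|0\ra$, with $\Omega$ antisymmetric and $\|\Omega\|\le1/4$. The identities
$$a_j\Psi_0=\sum_l\Omega_{jl}a_l^*\Psi_0,\qquad\la B|a_l^*=\sum_jB_{jl}\la B|a_j$$
give $g_{\Psi_0}=-f_{\Psi_0}\Omega-g_{\Psi_0}B\Omega$. Hence $\|g_{\Psi_0}\|\le|f_{\Psi_0}|/3$ on $\DD$. By \eqref{lip}, $f_{\Psi_0}$ has no zeros there, so $\Psi_0\in\mathcal C$.

Moreover, $\Phi_0=\Gamma(\Pi\oplus\Pi^T)\,2^{-N}W_O2^N\Psi_0$. As before, it suffices to evaluate $m_0$ at matrices $B$ that are invariant under the projection. Lemma \ref{loc}, \eqref{lip} and \eqref{norms} then give $|m_0|\le C_O$ on $\DD$.

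{\it Conclusion.} By proposition \ref{cone}, the denominator $f_{\Psi_{\beta/2}}(B_*)$ is not zero, and
$$\la O\ra_{\beta,V(\cdot)}=m_{\beta/2}(B_*)\in\Sigma_{\beta/2}\subset\Sigma_\tau\subset\Sigma_0 .$$
The set $\Sigma_\tau$ depends only on $V(t)$ for $|t|<\tau$, and its diameter is at most $2C_Oe^{-\delta\tau}$. \qed

\medskip
{\bf Proof of proposition \ref{an}.} The claims about the trace and about $\la O\ra_\beta$ follow from lemma \ref{th} with constant $V(t)$.

For the others, take $V(t)=V+z\lambda(t)O'$, where $\lambda$ is piecewise continuous, $|\lambda|\le1$, and $|z|\,\|O'\|_\kappa\le\delta/60$. Lemma \ref{th} applies, since $\frac1{40}+\frac1{60}=\frac1{24}$. The function $z\mapsto\la O\ra_{\beta,V(\cdot)}$ is holomorphic. By Duhamel's formula, its derivative at $z=0$ is $-\int\lambda(t)K_\beta(t)\,dt$.

If $\lambda$ vanishes for $|t|<\tau$, this function differs from its value at $z=0$ by at most $2C_Oe^{-\delta\tau}$. Cauchy's estimate gives $|\int\lambda K_\beta|\le C_{O,O'}e^{-\delta\tau}$. Taking the supremum over $\lambda$ proves \eqref{an1}.

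For \eqref{an2}, extend $\lambda$ by zero outside $[-\beta/2,\beta/2]$. Then apply Cauchy's estimate to $\la O\ra_{\beta,V(\cdot)}-\la O\ra_{\beta',V(\cdot)}$, using lemma \ref{th} with $\tau=\beta/2$. \qed

\section{The infinite volume limit}\label{s6}

We now prove corollary \ref{cor}. In its setting $\|V\|_\kappa\le2\kappa^4|U|\,\|v\|_1\le\delta_\mu/50$, and \eqref{mom} holds for every $p$. So theorem \ref{main} applies, and what remains is the existence of the limits. The finite volume currents of \cite{GMP} differ from ours by operators whose norm is smaller than any power of $1/L$. This does not affect the limits.

We use one result of \cite[Proposition 4.1]{GMP}. It states, in particular, that there is $U_1>0$ such that, for $|U|<U_1$ and large $\beta$, $L^{-2}\widehat K_{ij}(\omega)$ converges as $L\to\infty$ at each Matsubara frequency. By proposition \ref{an}, these functions of $U$ are holomorphic and uniformly bounded on an open disc that contains the interval of the corollary. Vitali's theorem extends the convergence to this disc.

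\medskip
{\it The Schwinger term.} The quantity $\mathcal AL^2G_\beta(0,A)$ is the second derivative $\partial_i\partial_j$ of the free energy of $\HH(A)$, so its average vanishes. By \eqref{avg}, $L^{-2}\la\mathcal S_{ij}\ra_\beta$ has the same limit as $L^{-2}\widehat K_{ij}(0)$ when $L\to\infty$. By \eqref{an2}, this limit converges as $\beta\to\infty$.

\medskip
{\it The real-time correlation.} Let $c_{\beta,L}(t)=L^{-2}\la[e^{i\HH t}J_ie^{-i\HH t},J_j]\ra_\beta$. Even monomials with disjoint supports commute, so
$$\sum_{a,b}(\rho_a-\rho_b)E_{ba}|(J_i)_{ab}|^2=\la[J_i,[\HH,J_i]]\ra_\beta\le CL^2 .$$
By this bound, \eqref{chi} and the Cauchy--Schwarz inequality, $c_{\beta,L}$ and its derivative are bounded uniformly in $t,\beta,L$. The family $c_{\beta,L}$ is therefore precompact for locally uniform convergence.

A bounded continuous function $c$ on $(-\infty,0]$ is determined by the integrals $\int e^{\omega t}c(t)\,dt$ at the positive Matsubara frequencies. This follows from the Weierstrass approximation theorem in the variable $e^{2\pi t/\beta}$. By lemma \ref{rec}, these integrals of $c_{\beta,L}$ converge as $L\to\infty$. Hence $c_{\beta,L}(t)$ converges for $t\le0$.

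By lemma \ref{rec} and proposition \ref{an}, for each $\omega>0$ the quantity $L^{-2}\mathcal R_{ij}(\omega)$ is Cauchy as $\beta\to\infty$, uniformly in $L$. The same compactness argument then shows that $\lim_\beta\lim_Lc_{\beta,L}(t)$ exists for $t\le0$.

\medskip
By dominated convergence, these limits commute with the time integral in \eqref{kubo}. Since $\sigma_{12}^{\beta,L}(\omega)$ converges as $L\to\infty$, \eqref{mainbound} with small $\omega$ and large $\beta$ forces $\nu_L$ to be eventually equal to a constant $\nu$. Letting $L\to\infty$, $\beta\to\infty$ and $\omega\to0^+$ in \eqref{mainbound} gives $\sigma_{ij}(U)=\epsilon_{ij}\nu/2\pi$, and $\nu$ does not depend on $U$. \qed

\appendix
\section{The Haldane model and optimality of the threshold}

Consider the Haldane model in the notation of \cite[Appendix B]{GMP}, with fixed hoppings $t_1,t_2$, phase $\phi=\pi/2$, staggered potential $W$, and $\mu=0$. Its bands are $\pm(m(\vec k)^2+t_1^2|\Omega(\vec k)|^2)^{1/2}$. The function $\Omega$ vanishes linearly at two points, where the smooth function $m(\vec k)$ takes the values $m_\pm=W\pm3\sqrt3\,t_2$. The Hall conductivity, computed there, is $({\rm sign}\,m_--{\rm sign}\,m_+)/4\pi$.

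Choose $W=3\sqrt3\,t_2+m$, with $m>0$ small. Add a third orbital $f$, of energy $-1$ and without hopping. Then $\sigma_{12}(0)=0$, and $cm\le\delta_\mu\le m$ for some $c>0$ independent of $m$. Take
$$V=U\sum_{\vec x}n_{(\vec x,f)}\big(n_{(\vec x,A)}-n_{(\vec x,B)}\big),\qquad U=-2m .$$
Thus $\|v\|_1=1$ and $|U|\le2\delta_\mu/c$.

Let $\HH'$ be the free Hamiltonian with $W$ replaced by $W-2m$. It has $m_-=-m<0<m_+$, so it has a gap $\delta'>0$ and Hall conductivity $-1/2\pi$. We have
$$\HH=\HH'+2m\sum_{\vec x}(1-n_{(\vec x,f)})\big(n_{(\vec x,A)}-n_{(\vec x,B)}\big).$$
Let $E_0'$ be the ground state energy of $\HH'$. Let $N_{\rm qp}$ count its quasi-particles in the $A,B$ bands, and let $N_{\rm h}$ count the empty $f$ orbitals. Then
$$\HH-E_0'\ge\delta'N_{\rm qp}+(1-2m)N_{\rm h},$$
and the ground state of $\HH'$ is also a ground state of $\HH$.

The Gibbs variational principle gives $\la\HH-E'_0\ra_\beta\le3L^2\beta^{-1}\log2$. So the densities of $N_{\rm qp}$ and $N_{\rm h}$ vanish as $\beta\to\infty$, uniformly in $L$. By translation invariance, every limit point of the Gibbs states as $L\to\infty$ and $\beta\to\infty$ is the quasi-free ground state of $\HH'$. In this state the conserved quantities $n_{(\vec x,f)}$ are all equal to $1$, so $\HH$ and $\HH'$ have the same current correlations in it.

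Finally, by the Lieb--Robinson bound for finite-range fermionic interactions \cite{NSY}, at fixed $t$ the quantity $c_{\beta,L}(t)$ is the expectation of a fixed quasi-local observable, up to an error that vanishes as $L\to\infty$ uniformly in $\beta$. The Schwinger term per site is the expectation of a local observable. Hence $\sigma_{12}(U)=-1/2\pi\ne\sigma_{12}(0)$, whichever limit points are taken.

\begin{thebibliography}{99}
\bibitem{TKNN} D. J. Thouless, M. Kohmoto, M. P. Nightingale, M. den Nijs, Phys. Rev. Lett. {\bf49}, 405 (1982).
\bibitem{NTW} Q. Niu, D. J. Thouless, Y.-S. Wu, Phys. Rev. B {\bf31}, 3372 (1985).
\bibitem{AS} J. E. Avron, R. Seiler, Phys. Rev. Lett. {\bf54}, 259 (1985).
\bibitem{HM} M. B. Hastings, S. Michalakis, Commun. Math. Phys. {\bf334}, 433 (2015).
\bibitem{BBDF} S. Bachmann, A. Bols, W. De Roeck, M. Fraas, {\it Quantization of conductance in gapped interacting systems}, arXiv:1707.06491.
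\bibitem{GMP} A. Giuliani, V. Mastropietro, M. Porta, {\it Universality of the Hall conductivity in interacting electron systems}, Commun. Math. Phys. {\bf349}, 1107 (2017), arXiv:1511.04047.
\bibitem{Ha} M. B. Hastings, {\it The stability of free Fermi Hamiltonians}, arXiv:1706.02270.
\bibitem{DS} W. De Roeck, M. Salmhofer, {\it Persistence of exponential decay and spectral gaps for interacting fermions}, arXiv:1712.00977.
\bibitem{Ko} T. Koma, {\it Stability of the spectral gap for lattice fermions}, arXiv:2005.04548.
\bibitem{MMMTW} G. Marcelli, T. Miyao, D. Monaco, S. Teufel, M. Wesle, {\it The colored Hofstadter butterfly as a many-body quantum Hall phase diagram}, arXiv:2606.26256.
\bibitem{GMP2} A. Giuliani, V. Mastropietro, M. Porta, {\it Quantization of the interacting Hall conductivity in the critical regime}, arXiv:1803.11213.
\bibitem{FGR} S. Fabbri, A. Giuliani, R. Reuvers, {\it Universality of the topological phase transition in the interacting Haldane model}, arXiv:2504.00853.
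\bibitem{Ru} H. H. Rugh, {\it Cones and gauges in complex spaces: spectral gaps and complex Perron--Frobenius theory}, Ann. of Math. {\bf171}, 1707 (2010).
\bibitem{Du} L. Dubois, {\it Projective metrics and contraction principles for complex cones}, J. London Math. Soc. {\bf79}, 719 (2009).
\bibitem{RT} C. Rayudu, J. Takahashi, {\it Spectral gap of Lee--Yang Hamiltonians}, arXiv:2607.10765.
\bibitem{BGLW} S. Bravyi, D. Gosset, Y. Liu, B. Wong, {\it Efficient quantum algorithm for Heisenberg spin systems}, arXiv:2607.14401.
\bibitem{Ho} J. Hofgard, {\it The geometry of Lee--Yang tensors}, arXiv:2610.09485.
\bibitem{RMZT} C. Rayudu, T. Misawa, A. Zhao, J. Takahashi, {\it Lee--Yang theorem for fermions}, arXiv:2609.23942.
\bibitem{Wa} H. Watanabe, {\it Insensitivity of bulk properties to the twisted boundary condition}, Phys. Rev. B {\bf98}, 155137 (2018).
\bibitem{NSY} B. Nachtergaele, R. Sims, A. Young, {\it Lieb--Robinson bounds, the spectral flow, and stability of the spectral gap for lattice fermion systems}, arXiv:1705.08553.
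\end{thebibliography}

\end{document}
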